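\documentclass{amsproc}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}
\allowdisplaybreaks

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\RN}{\mathrm{N}}
\newcommand{\RP}{\mathrm{P}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Sym}{\mathrm{Sym}^2}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\rn}{\mathrm{n}}
\newcommand{\ra}{\mathrm{a}}
\newcommand{\bn}{\bar{\mathrm{n}}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\SF}{\mathscr{F}}
\newcommand{\SG}{\mathscr{G}}
\newcommand{\ba}{\boldsymbol{a}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
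\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[On the Exact Order of the Spectral Large Sieve]{On the Exact Order of the Spectral Large Sieve over the Gaussian Field and Large Sieve Inequalities over Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we determine up to absolute constants the spectral large sieve constant for the Hecke congruence subgroups of $\SL_2(\BZ[i])$, uniformly in the level, on spectral rectangles centered at the origin whose sides exceed an absolute constant. On thin rectangles it may exceed `size plus length' by a power. We also disprove the conjectural large sieve inequality for Maass cusp forms on the Picard manifold: the true constant is of order $K^2\sqrt{N}+N$ for $N \geqslant K^2$, rather than $K^3+N$. Moreover, we answer a question of Watt on short spectral intervals, and extend the inequalities of Deshouillers--Iwaniec and Jutila to every number field with no loss of $\varepsilon$.
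\end{abstract}

\subjclass[2020]{11F30, 11F70, 11F72, 11N35}
\keywords{Spectral large sieve, Kleinian groups, Kirillov model, Bessel operators, base change}

\maketitle

{\small \tableofcontents}

\section{Introduction}

The spectral large sieve expresses the almost orthogonality of the Fourier coefficients of automorphic forms. For instance, let $u_j$ run over an orthonormal basis of Maass cusp forms for $\Gamma_0(q) \subset \SL_2(\BZ)$, with Laplace eigenvalues $\frac14+t_j^2$ and Fourier coefficients $\rho_j(n)$. The inequality of Deshouillers and Iwaniec \cite[Theorem 2]{DI} reads:
\begin{equation}\label{eq: DI}
\sum_{|t_j| \le T} \frac{1}{\cosh (\pi t_j)} \bigg| \sum_{N < n \le 2N} a_n \rho_j(n) \bigg|^2 \ll_{\varepsilon} \bigg( T^2 + \frac{N^{1+\varepsilon}}{q} \bigg) \|\ba\|^2 ,
\end{equation}
where $\|\ba\|^2=\sum |a_n|^2$, while, for $q=1$ and $1 \le K \le T$, the refinement of Jutila \cite[Theorem 1.1]{Jutila} reads:
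\begin{equation}\label{eq: Jutila}
\sum_{T \le t_j \le T+K} \frac{1}{\cosh (\pi t_j)} \bigg| \sum_{n \le N} a_n \rho_j(n) \bigg|^2 \ll_{\varepsilon} (TK + N)(TN)^{\varepsilon} \|\ba\|^2 .
\end{equation}
Apart from the $\varepsilon$, both have the optimal shape: the size of the family plus the length of the sum.

\subsection{The inequalities of Watt and Qi}

Over $\BQ(i)$ the spectrum has two parameters, $\kappa \in \BR$ and $p \in \BZ$, and one averages over a rectangle $|\kappa| \le K$, $|p| \le P$, of Plancherel measure about $KP(K^2+P^2)$. Let $N$ now bound the {\it norm} of the Gaussian integers $n$. For $\Gamma_0(q) \subset \SL_2(\BZ[i])$, Watt \cite[Theorem 1]{Watt} proved the counterpart of \eqref{eq: DI} with the constant
\begin{equation}\label{eq: Watt}
\big(K^2+P^2\big) \bigg( KP + \frac{N^{1+\varepsilon}}{|q|^2 \sqrt{KP}} \bigg).
\end{equation}
For $\PGL_2(\BZ[i])$, this was improved by Qi \cite[Theorem 1]{Qi} to
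\begin{equation}\label{eq: Qi}
\big(K^2+P^2\big) \bigg( KP + K^{1+\varepsilon} + P^{1+\varepsilon} + \frac{N^{1+\varepsilon}}{KP} \bigg),
\end{equation}
which has the optimal shape when $K = P$. Two problems were left open in these works.
\begin{itemize}
\item[(1)] What is the true constant on a thin rectangle? The main case is that of the Hecke--Maass cusp forms $u_j$ on $\PGL_2(\BZ[i]) \backslash \mathbb{H}^3$, for which $p=0$. Here the conjectural inequality formulated in \cite[\S 1.5]{Qi} is
\begin{equation}\label{eq: conj}
\sum_{\kappa_j \le K} \frac{1}{L(1,\Sym u_j)} \bigg| \sum_{N/2 < \RN \fn \le N} a_{\fn} \lambda_j(\fn) \bigg|^2 \overset{?}{\ll}_{\varepsilon} \big(K^3 + N^{1+\varepsilon}\big) \|\ba\|^2 .
\end{equation}
\item[(2)] Is there an analogue of \eqref{eq: Jutila}? This is asked in the opening paragraph of \cite{Watt}.
\end{itemize}

\subsection{Purpose of the paper}

We shall solve both problems. Part I is analytic and concerns discrete groups. We prove that, for $K$ and $P$ larger than an absolute constant, the large sieve constant for $\Gamma_0(q)$, with the continuous spectrum included, has the exact order
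\begin{equation}\label{eq: answer}
\bigg( K^2+P^2+\frac{\sqrt{N}}{|q|} \bigg) \bigg( KP+\frac{\sqrt{N}}{|q|} \bigg).
\end{equation}
The upper bound and its short-interval versions hold for every cofinite Kleinian group with a cusp.

Part II is arithmetic and concerns Hecke eigenvalues of cusp forms. We extend \eqref{eq: DI} and \eqref{eq: Jutila} to all number fields, and we show that \eqref{eq: conj} is {\it false}, over $\BQ(i)$ and over every other imaginary quadratic field. For $N=K^3$, say, the best constant has order $K^{7/2}$.

Note that, for $\PGL_2(\BZ[i])$ and up to a factor $(KPN)^{\varepsilon}$, the upper bound \eqref{eq: answer} already follows from \eqref{eq: Qi} on enlarging the shorter side of the rectangle. In this particular case, the new points are the lower bound and the removal of $\varepsilon$.

\subsection{Remarks on the method}

The proofs of \eqref{eq: Watt} and \eqref{eq: Qi} rest on the Kuznetsov formula of Bruggeman and Motohashi \cite{BM} and on estimates for complex Bessel integrals. We shall use only the Bessel {\it differential operators}, acting on the Kirillov model, along with Poincar\'e series of compact support.

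Several ingredients have precedents. Localized test vectors are a basic tool of Michel--Venkatesh \cite{MV} and Nelson--Venkatesh \cite{NV}, and Lemma \ref{lem: test} may be viewed as an anisotropic, short-interval variant of the analytic newvectors of Jana and Nelson \cite{JN}. Bounding Fourier coefficients by counting the overlaps of a horospherical region is classical (see \cite[Lemma 2.10, Theorem 3.2]{Iwaniec}). A framework for optimal large sieve inequalities over $\BQ$ is developed in \cite{HPY}. For other families in which `size plus length' fails, the reader is referred to \cite{IL,DR,FDH}.

\part*{I. Analytic Part}

\section{Main Results I: The Large Sieve for Discrete Groups}

\subsection{Notation}

Let $A$ be a finite product of copies of $\BR$ and $\BC$, of real dimension $\ell$. Let $\sigma$ run over the $\ell$ homomorphisms of $\BR$-algebras $A \to \BC$, and put
\[
z_{\sigma} = \sigma(z), \qquad \Tr\, z = \sum_{\sigma} z_{\sigma}, \qquad \RN z = \prod_{\sigma} |z_{\sigma}|, \qquad \psi(z) = \exp(2\pi i \, \Tr\, z).
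\]
Let $dy$ be the Lebesgue measure and $d^{\times}y = dy/\RN y$. In $G = \PGL_2(A)$, define
\[
\rn(x) = \begin{pmatrix} 1 & x \\ & 1 \end{pmatrix}, \qquad \ra(y) = \begin{pmatrix} y & \\ & 1 \end{pmatrix}, \qquad \bn(u) = \begin{pmatrix} 1 & \\ u & 1 \end{pmatrix}.
\]
The elements $[x,y,u] = \rn(x)\ra(y)\bn(u)$ form an open set of full measure, on which we normalize the Haar measure as $dx \, d^{\times}y \, du/\RN y$.

An irreducible unitary representation $\pi$ of $G$ is {\it generic} if all its factors are infinite dimensional. Such a $\pi$ will always be realized in its Kirillov model on $L^2(A^{\times}, d^{\times}y)$ (see \cite{JL}, \cite[\S 3]{MV}), so that
\[
\pi(\rn(x)\ra(t)) v(y) = \psi(xy) v(ty).
\]
The vectors in $\pi^{\infty}$ are smooth functions, and $v \mapsto v(1)$ is, up to scalars, the only continuous $\psi$-Whittaker functional on $\pi^{\infty}$.

Let $\mu_{\pi} \in A$ be the Casimir eigenvalue of $\pi$, normalized as in \S \ref{sec: Bessel}. On a real factor it equals $\frac14+t^2$, where $t$ is the usual spectral parameter, with $t = i(k-1)/2$ in weight $k$. On a complex factor, $\pi$ is induced from the character $\ra(y) \mapsto |y|^{i\kappa}(y/|y|)^p$, and
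\begin{equation}\label{eq: mu}
4\mu_{\pi} = 1 + (\kappa - ip)^2.
\end{equation}
Here $(\kappa,p) \in \BR \times \BZ$, up to sign, except for the complementary series, where $p=0$ and $i\kappa \in (-1,1)$.

\subsection{Fourier coefficients}\label{sec: Fourier}

Let $\Gamma \subset G$ be a discrete subgroup such that $\Gamma \cap \rn(A) = \rn(\Lambda)$ for a lattice $\Lambda \subset A$, of covolume $V$. Assume that, for some $Q>0$,
\begin{equation}\label{eq: Q}
\RN \big(c^2/\det \gamma\big) \ge Q^2 \qquad \text{for all } \gamma = \begin{pmatrix} * & * \\ c & * \end{pmatrix} \in \Gamma \text{ with } c \neq 0.
\end{equation}
Let $\Gamma_{\infty}$ be the group of upper triangular elements $\rn(b)\ra(\epsilon)$ of $\Gamma$. We call these $\epsilon$ the {\it multipliers}. Let $\Lambda'$ be the set of $m \in A^{\times}$ with $\psi(m\Lambda)=1$. A subset of $\Lambda'$ is {\it reduced} if no quotient of two distinct elements is a multiplier.

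By a {\it spectrum} for $\Gamma$ we mean a measure space $(\Pi, d\pi)$ of generic representations, each with a continuous $G$-map $\iota_{\pi} : \pi^{\infty} \to C^{\infty}(\Gamma \backslash G)$, such that Bessel's inequality
\begin{equation}\label{eq: Bessel ineq}
\int_{\Pi} \|f\|_{\pi}^2 \, d\pi \le \|f\|^2_{L^2(\Gamma \backslash G)}, \qquad \|f\|_{\pi} = \sup_{\|v\|=1} |\langle \iota_{\pi} v, f \rangle|,
\end{equation}
holds for all bounded measurable $f$ of compact support on $\Gamma \backslash G$. By the uniqueness of Whittaker functionals, there are numbers $\rho_{\pi}(m)$, for $m \in \Lambda'$, such that
\begin{equation}\label{eq: rho}
\frac{1}{\sqrt{V}} \int_{A/\Lambda} \iota_{\pi} v(\rn(x)\ra(y)) \psi(-mx) \, dx = \frac{\rho_{\pi}(m)}{\sqrt{\RN m}} \, v(my).
\end{equation}

\begin{defn}
For measurable $\SF \subset \Pi$, let $\Delta(\SF; N)$ be the least constant such that
\[
\int_{\SF} \bigg| \sum_{\RN m \le N} a_m \rho_{\pi}(m) \bigg|^2 d\pi \le \Delta(\SF;N) \|\ba\|^2
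\]
for all sequences $\ba$ supported on a finite reduced subset of $\Lambda'$.
\end{defn}

For $A = \BC$ there are at most six multipliers, so omitting the word `reduced' changes $\Delta(\SF;N)$ by a factor of at most $6$.

\subsection{The large sieve for Kleinian groups}

Let $A=\BC$, and let $\Gamma$ be cofinite with a cusp at $\infty$. We take for $\Pi$ the full spectral decomposition, discrete and continuous, of the orthogonal complement of the constants in $L^2(\Gamma \backslash G)$. Thus \eqref{eq: Bessel ineq} is an equality if $f$ has mean zero (see \cite[\S\S 1.7, 1.8]{Watt} for $\Gamma_0(q)$). Let $c_{\Gamma}>0$ be the least non-zero value of $|c|$ on $\Gamma$, the matrices being normalized to have determinant $1$. Then \eqref{eq: Q} holds with $Q = c_{\Gamma}^2$.

\begin{thm}\label{thm: Klein}
Put $Z = \sqrt{N}/c_{\Gamma}$. For $K, P \ge 1$ we have
\begin{equation}\label{eq: long}
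\Delta \big( \{ |\kappa| \le K, \, |p| \le P \}; N \big) \ll \big(K^2+P^2+Z\big)(KP+Z).
\end{equation}
For $1 \le P \le K \le T$, and with $\kappa$ restricted to be real, we have
\begin{align}
\label{eq: short} \Delta \big( \{ |\kappa - T| \le K, \, |p| \le P \}; N \big) & \ll (TK+Z)(TP+Z), \\
\label{eq: disc} \Delta \big( \{ |\kappa + ip - \nu| \le K \}; N \big) & \ll T^2K^2+Z^2, \qquad (\nu \in \BC, \ |\nu| = T),
\end{align}
and {\rm\eqref{eq: short}} remains valid if $\kappa$ and $p$ are interchanged. The implied constants are absolute.
\end{thm}

\begin{thm}\label{thm: sharp}
Let $\Gamma$ be the image in $\PGL_2(\BC)$ of $\Gamma_0(q) \subset \SL_2(\BZ[i])$. There is an absolute constant $C$ such that, for all $q \neq 0$, $N \ge 1$, and $K, P \ge C$,
\[
\Delta \big( \{ |\kappa| \le K, \, |p| \le P \}; N \big) \asymp \bigg( K^2+P^2+\frac{\sqrt{N}}{|q|} \bigg) \bigg( KP+\frac{\sqrt{N}}{|q|} \bigg),
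\]
with absolute implied constants.
\end{thm}

Thus the bound $KP(K^2+P^2)+N/|q|^2$ holds precisely when $\sqrt{N}/|q| \ll KP$ or $\sqrt{N}/|q| \gg K^2+P^2$.

\subsection{The general inequality}

Write $A = \prod A_j$, where each {\it block} $A_j$ is $\BR$, $\BR^2$, or $\BC$. For $z \in A_j$, let $|z| = \max |z_{\sigma}|$. If $A_j$ has two homomorphisms $\sigma, \tau$ to $\BC$, put $[z] = |z_{\sigma}-z_{\tau}|$, and if $A_j=\BR$, put $[z]=0$.

\begin{defn}\label{defn: adm}
Let $1 \le h_j \le H_j \le h_j^2$, with $h_j=H_j$ if $A_j = \BR$, and regard $h = (h_j)$ and $H=(H_j)$ as elements of $A$. A family $\SF$ is $(h,H)$-admissible if, for all $\pi, \pi' \in \SF$ and on each block $A_j$,
\begin{equation}\label{eq: adm}
|\mu_{\pi}| \le h_j^2, \qquad [\mu_{\pi}] \le h_j^3/H_j, \qquad |\mu_{\pi}-\mu_{\pi'}| \le H_j, \qquad [\mu_{\pi}-\mu_{\pi'}] \le h_j.
\end{equation}
\end{defn}

\begin{thm}\label{thm: general}
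Let $\Gamma$ and $\Pi$ be as in {\rm\S \ref{sec: Fourier}}. If $\SF$ is $(h,H)$-admissible, then for all $N>0$
\[
\Delta(\SF;N) \ll \sqrt{(\RN h + N/Q)(\RN H + N/Q)},
\]
where the implied constant depends only on $\ell$.
\end{thm}

\section{Preliminaries}

\subsection{The Bessel operators}\label{sec: Bessel}

The complexified Lie algebra of $G$ is a sum of copies of $\mathfrak{sl}_2(\BC)$ indexed by $\sigma$. In the $\sigma$-th copy, let
\[
\sE_{\sigma} = \begin{pmatrix} 0&1\\0&0 \end{pmatrix}, \qquad \sD_{\sigma} = \frac12 \begin{pmatrix} 1&0\\0&-1 \end{pmatrix}, \qquad \sF_{\sigma} = \begin{pmatrix} 0&0\\1&0 \end{pmatrix}.
\]
The Casimir element $\nabla_{\sigma} = \sD_{\sigma} - \sD_{\sigma}^2 - \sE_{\sigma}\sF_{\sigma}$ acts on $\pi^{\infty}$ by $\mu_{\pi,\sigma}$. On functions of $[x,y,u]$ it is given by
\begin{equation}\label{eq: Casimir}
\nabla_{\sigma} = - y_{\sigma}^2 \frac{\partial^2}{\partial y_{\sigma}^2} - y_{\sigma} \frac{\partial^2}{\partial x_{\sigma} \partial u_{\sigma}} .
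\end{equation}
Indeed, this is clear at $u=0$, and $\nabla_{\sigma}$ commutes with right translations. Put $\partial_{\sigma} = \partial/\partial y_{\sigma}$. On applying \eqref{eq: Casimir} to the Whittaker function $\psi(x) \cdot \pi(\bn(u))v(y)$, we find that on $\pi^{\infty}$
\begin{equation}\label{eq: EDF}
\sE_{\sigma} = 2\pi i y_{\sigma}, \qquad \sD_{\sigma} = y_{\sigma}\partial_{\sigma}, \qquad \sF_{\sigma} = \frac{i}{2\pi} \bigg( y_{\sigma}\partial_{\sigma}^2 + \frac{\mu_{\pi,\sigma}}{y_{\sigma}} \bigg).
\end{equation}
Thus $\pi$ enters only through the potential of the Bessel operator $\sF_{\sigma}$.

Recall also that $C_c^{\infty}(A^{\times}) \subset \pi^{\infty}$. To see this, note that $\pi^{\infty}$ is a core for the generator of any one-parameter subgroup. By \eqref{eq: EDF} and partial integration, $C_c^{\infty}(A^{\times})$ therefore lies in the domain of each generator and is stable under it.

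Finally, the operator $\mathrm{Ad}(\bn(u)^{-1})$ maps
\begin{equation}\label{eq: Ad}
\sD_{\sigma} \mapsto \sD_{\sigma} - u_{\sigma}\sF_{\sigma}, \qquad \sE_{\sigma} \mapsto \sE_{\sigma} + 2u_{\sigma}\sD_{\sigma} - u_{\sigma}^2 \sF_{\sigma}.
\end{equation}

\subsection{Poincar\'e series}

Let $Y = \{ y \in A : |y_{\sigma}-1| \le 1/2 \text{ for all } \sigma \}$, and let $U \subset A$ be compact. Let $W(y,u)$ be a bounded measurable function supported on $Y \times U$. Define
\[
\|W\|^2 = \iint |W(y,u)|^2 \frac{d^{\times}y \, du}{\RN y}, \qquad I_{\pi}(v) = \iint \pi(\bn(u))v(y) \, \overline{W(y,u)} \, \frac{d^{\times}y \, du}{\RN y}.
\]
By Cauchy--Schwarz,
\begin{equation}\label{eq: I bound}
|I_{\pi}(v)|^2 \ll \vol(U) \|W\|^2 \|v\|^2 .
\end{equation}
Let $\ba$ be supported on a finite reduced set of $m$ with $\RN m \le N$. Define
\begin{equation}\label{eq: Phi}
\Phi([x,y,u]) = \frac{1}{\sqrt V} \sum_{m} \frac{\overline{a}_m}{\sqrt{\RN m}} \psi(mx) W(my,u), \qquad \RP\Phi(g) = \sum_{\gamma \in \rn(\Lambda)\backslash \Gamma} \Phi(\gamma g),
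\end{equation}
where $\Phi$ is extended to $G$ by zero. Then $\Phi$ has compact support modulo $\rn(\Lambda)$, and it vanishes outside
\[
\mathscr{S} = \big\{ [x,y,u] : \RN y \ge 2^{-\ell}/N, \ u \in U \big\}.
\]
The multipliers preserve $\Lambda$ and so have norm $1$. Hence $\mathscr{S}$ is left $\Gamma_{\infty}$-invariant.

\begin{lem}\label{lem: Poincare}
Let $M$ be the largest size of a subset of $U$ in which any two distinct points satisfy $\RN(u-u') \ge 2^{-\ell} Q/N$. For each $g \in G$, there are at most $M$ cosets $\gamma \in \Gamma_{\infty} \backslash \Gamma$ with $\gamma g \in \mathscr{S}$. Moreover,
\begin{align}
\label{eq: unfold} \langle \iota_{\pi}v, \RP\Phi \rangle & = I_{\pi}(v) \sum_m a_m \rho_{\pi}(m), \\
\label{eq: P bound} \|\RP\Phi\|^2 & \le M \|\ba\|^2 \|W\|^2,
\end{align}
with equality in {\rm\eqref{eq: P bound}} if $M=1$.
\end{lem}

\begin{proof}
Suppose that $[x',y',u'] = \gamma [x,y,u]$, with both points in $\mathscr{S}$ and $\gamma \in \Gamma \smallsetminus \Gamma_{\infty}$. Then $\gamma = \rn(x')\ra(y')\bn(u'-u)\ra(y)^{-1}\rn(-x)$, so that
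\[
c^2/\det\gamma = (u'-u)^2/yy' .
\]
Now \eqref{eq: Q} gives $\RN(u'-u) \ge 2^{-\ell}Q/N$, which proves the first assertion.

The identity \eqref{eq: unfold} follows by unfolding, by \eqref{eq: rho} applied to $\pi(\bn(u))v$, and by the change $y \to y/m$.

Let $\Phi_1(g)$ be the sum of $\Phi(\gamma g)$ over $\gamma \in \rn(\Lambda)\backslash\Gamma_{\infty}$. As a function of $x$, the term with multiplier $\epsilon$ has frequencies $\epsilon m$. Since the support of $\ba$ is reduced, only the term with $\epsilon=1$ can pair non-trivially with $\Phi$. Hence
\[
\int_{\Gamma_{\infty}\backslash G} |\Phi_1|^2 = \int_{\rn(\Lambda)\backslash G} \Phi_1 \overline{\Phi} = \int_{\rn(\Lambda)\backslash G} |\Phi|^2 = \|\ba\|^2\|W\|^2 .
\]
The sum $\RP\Phi(g) = \sum_{\Gamma_{\infty}\backslash\Gamma} \Phi_1(\gamma g)$ has at most $M$ non-zero terms. So \eqref{eq: P bound} follows from Cauchy--Schwarz, which is an equality when $M=1$.
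\end{proof}

\section{Proof of Theorems \ref{thm: Klein} and \ref{thm: general}: The Upper Bounds}

\subsection{A lemma on test vectors}

The main point is that a single bump function evolves under $\bn(u)$ in nearly the same way in all the members of an admissible family.

\begin{lem}\label{lem: test}
Let $\SF$ be $(h,H)$-admissible and non-empty. For $0<\delta \le 1$, define $U = \prod U_j$ by
\begin{equation}\label{eq: U}
U_j = \big\{ u \in A_j : |u| \le \delta/h_j, \ |\Tr\, u| \le \delta/H_j \big\}.
\end{equation}
There exist a unit vector $v \in C_c^{\infty}(A^{\times})$ and a continuous function $(y,u) \mapsto v_u(y)$, with $v_u$ supported on $Y$ and $\|v_u\| \le 1$, such that
\[
\langle \pi(\bn(u))v, v_u \rangle = 1 + O_{\ell}(\delta), \qquad (\pi \in \SF, \ u \in U).
\]
\end{lem}

\begin{proof}
By taking tensor products, we may assume that there is only one block. Let it first be $\BR^2$ or $\BC$, with homomorphisms $\sigma, \tau$. Put $\eta = h/H$, so that $1/h \le \eta \le 1$.

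\smallskip
{\it Step 1: The vector.} Use real coordinates $s, t$ with $y_{\sigma} = s+\jmath t$ and $y_{\tau} = s - \jmath t$, where $\jmath = 1$ or $i$. Fix a non-zero $\phi \in C_c^{\infty}(-1/8,1/8)$, and let $v$ be the multiple of $\phi(s-1)\phi(t/\eta)$ of norm $1$. In the $L^2$-norm, each $\partial_{\sigma}$ or $\partial_{\tau}$ applied to $v$ costs $O(1/\eta)$. On the other hand, $\partial_{\sigma}+\partial_{\tau} = \partial/\partial s$ and $\sD_{\sigma}+\sD_{\tau} = s\,\partial/\partial s + t\,\partial/\partial t$ cost $O(1)$. Also, $y_{\sigma}-y_{\tau} \ll \eta$ on the support of $v$, and
\[
y_{\sigma}\partial_{\sigma}^2 - y_{\tau}\partial_{\tau}^2 = (y_{\sigma}-y_{\tau})\partial_{\sigma}^2 + y_{\tau}(\partial_{\sigma}+\partial_{\tau})(\partial_{\sigma}-\partial_{\tau}).
\]
Fix $\pi_0 \in \SF$. By \eqref{eq: EDF} and the first two conditions in \eqref{eq: adm}, we have in $\pi_0$
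\begin{equation}\label{eq: v bounds}
\begin{gathered}
\|(\sE_{\sigma}-\sE_{\tau})v\| \ll \eta, \qquad \|\sD_{\sigma}v\| \ll h, \qquad \|(\sD_{\sigma}+\sD_{\tau})v\| \ll 1, \\
\|\sF_{\sigma}v\| \ll \eta^{-2}+h^2 \ll h^2, \qquad \|(\sF_{\sigma}-\sF_{\tau})v\| \ll \eta^{-1} + \eta h^2 \ll \eta h^2,
\end{gathered}
\end{equation}
and likewise with $\sigma$ and $\tau$ interchanged.

\smallskip
{\it Step 2: Propagation.} Put $w_u = \pi_0(\bn(u))v$. We claim that, for $u \in U$,
\begin{equation}\label{eq: w bounds}
\|\sD_{\sigma}w_u\| + \|\sD_{\tau}w_u\| \ll h, \qquad \|(y_{\sigma}-y_{\tau})w_u\| \ll \eta .
\end{equation}
Recall that $|u| \le 1/h$ and $|u_{\sigma}+u_{\tau}| \le \eta/h$. By unitarity and \eqref{eq: Ad}, we have $\|\sD_{\sigma}w_u\| = \|(\sD_{\sigma}-u_{\sigma}\sF_{\sigma})v\| \ll h$. In the same way, $\|(\sE_{\sigma}-\sE_{\tau})w_u\|$ is the norm of
\begin{align*}
(\sE_{\sigma}-\sE_{\tau})v & + 2u_{\sigma}(\sD_{\sigma}+\sD_{\tau})v - 2(u_{\sigma}+u_{\tau})\sD_{\tau}v \\
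& - u_{\sigma}^2(\sF_{\sigma}-\sF_{\tau})v - (u_{\sigma}^2-u_{\tau}^2)\sF_{\tau}v ,
\end{align*}
and each of the five terms has norm $O(\eta)$ by \eqref{eq: v bounds}.

\smallskip
{\it Step 3: Comparison.} Fix a smooth function $0 \le \xi \le 1$, supported on $Y$ and equal to $1$ for $|y-1| \le 1/4$. Define $v_u = \xi w_u$. For $\pi \in \SF$ and $u \in U$, consider
\[
J(r) = \langle \pi(\bn(ru))v, \xi w_{ru} \rangle, \qquad (0 \le r \le 1).
\]
Then $J(0)=1$. Let $L$ and $L_0$ be the actions of $u_{\sigma}\sF_{\sigma}+u_{\tau}\sF_{\tau}$ in $\pi$ and $\pi_0$, and write $w = w_{ru}$. As $L$ is skew-symmetric and $\xi w \in \pi^{\infty}$, we have
\[
J'(r) = \langle \pi(\bn(ru))v, \ \xi L_0 w - L(\xi w) \rangle .
\]
Put $z = \mu_{\pi}-\mu_{\pi_0}$. By \eqref{eq: EDF},
\[
L(\xi w) - \xi L_0 w = \frac{i}{2\pi} \bigg( \sum_{\varsigma = \sigma, \tau} u_{\varsigma} \big( 2 (\partial_{\varsigma}\xi) \sD_{\varsigma} w + y_{\varsigma} (\partial_{\varsigma}^2\xi) w \big) + \Tr(uz/y) \xi w \bigg).
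\]
The $\varsigma$-sum has norm $O(\delta)$ by the first bound in \eqref{eq: w bounds}. On $Y$, the last two conditions in \eqref{eq: adm} give
\[
\Tr \Big(\frac{uz}{y}\Big) = \frac{(u_{\sigma}+u_{\tau})z_{\tau}}{y_{\tau}} + \frac{u_{\sigma}(z_{\sigma}-z_{\tau})}{y_{\sigma}} + u_{\sigma}z_{\tau}\frac{y_{\tau}-y_{\sigma}}{y_{\sigma}y_{\tau}} \ll \delta + \frac{\delta}{\eta}|y_{\sigma}-y_{\tau}| .
\]
So the remaining term has norm $O(\delta)$ by the second bound in \eqref{eq: w bounds}. Hence $J'(r) \ll \delta$ and $J(1) = 1+O(\delta)$.

\smallskip
For the block $\BR$, take $v$ proportional to $\phi(y-1)$. Then $\|\sD w_u\| \ll h$ as before, and $uz/y \ll \delta$ on $Y$ since $h=H$. So Step 3 applies again.
\end{proof}

\subsection{Proof of Theorem \ref{thm: general}}

Fix $\delta$, in terms of $\ell$, so that the error in Lemma \ref{lem: test} is at most $1/2$. Let $W(y,u) = \RN y \cdot v_u(y)$ for $u \in U$, and $W(y,u)=0$ otherwise. Then $\|W\|^2 \ll \vol(U)$, and $|I_{\pi}(v)| \ge \vol(U)/2$ for all $\pi \in \SF$. By \eqref{eq: Bessel ineq} and Lemma \ref{lem: Poincare},
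\[
\Delta(\SF;N) \ll M/\vol(U).
\]
Let $X=(X_j)$ be any tuple of positive numbers with $\RN X = N/Q$. A two-dimensional $U_j$ has length $\asymp 1/h_j$ and width $\asymp 1/H_j$, so it is covered by $O((1+X_j/h_j)(1+X_j/H_j))$ sets of diameter less than $1/(2X_j)$. For a one-dimensional $U_j$, we need $O(1+X_j/h_j)$ such sets. Any two points in a product of these sets satisfy $\RN(u-u') < 2^{-\ell}Q/N$. Therefore
\[
M/\vol(U) \ll \sqrt{\RN(h+X) \, \RN(H+X)} .
\]
It remains to choose $X$. If $N/Q \le \RN h$, we may take all $X_j \le h_j$. If $N/Q \ge \RN H$, we may take all $X_j \ge H_j$. Otherwise, we may take all $X_j \in [h_j,H_j]$. In each case $\RN(h+X) \ll \RN h + \RN X$ and $\RN(H+X) \ll \RN H + \RN X$, and the theorem follows.

\subsection{Proof of Theorem \ref{thm: Klein}}

For $A = \BC$ we have $[\mu] = 2|\Im \mu|$, and the bound in Theorem \ref{thm: general} is $O((h+Z)(H+Z))$. We check \eqref{eq: adm} by means of \eqref{eq: mu}.

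In \eqref{eq: long} we have $|\mu_{\pi}| \le (K^2+P^2)/2$ and $[\mu_{\pi}] \le KP$, so we may take $h = 2KP$ and $H = K^2+P^2$. In \eqref{eq: short} and its transpose we have $|\mu_{\pi}| \le 2T^2$, $[\mu_{\pi}] \le 2TP$, and $|\mu_{\pi}-\mu_{\pi'}| \le 4TK$, so we may take $h=4TP$ and $H=4TK$. In \eqref{eq: disc} we have $|\mu_{\pi}| \le 2T^2$ and $|\mu_{\pi}-\mu_{\pi'}| \le 2TK$, so we may take $h=H=4TK$.

\section{Proof of Theorem \ref{thm: sharp}: The Lower Bound}

As $c_{\Gamma}=|q|$, the upper bound is \eqref{eq: long}. For the lower bound, we shall let $\ba$ be the indicator function of a thin rectangle. Part of the support of $\Phi$ then winds many times around a closed horocycle at the cusp $0$, with coherent phases, so that \eqref{eq: P bound} is essentially an equality.

\subsection{Setup}

Let $\beta>0$ be a small constant, to be fixed in \S \ref{sec: conclusion}. Until then, all implied constants are absolute, and in particular {\it independent of $\beta$}. Let $h, H>0$ and $\mu_0 \in \BR$ satisfy
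\begin{equation}\label{eq: parameters}
\eta = h/H \le 1, \qquad \eta h \ge \beta^{-3}, \qquad |\mu_0| \le H/\beta .
\end{equation}
Define
\[
B(\alpha) = \big\{ z \in \BC : |\Re z| \le \alpha, \ |\Im z| \le \eta\alpha \big\}, \qquad U = iB(1/h).
\]
We shall often use that $B(\alpha)B(\alpha') \subset B(2\alpha\alpha')$, and that $z \in 1+B(\alpha)$ implies $1/z \in 1+B(2\alpha)$ for $\alpha$ small.

Fix $\phi \in C_c^{\infty}(-1,1)$, with $0 \le \phi \le 1$ and $\phi = 1$ on $[-1/2,1/2]$, and let
\[
W(y,u) = \phi\Big(\frac{\Re y - 1}{\beta}\Big) \phi\Big(\frac{\Im y}{\beta\eta}\Big) \phi(H \Re u) \phi(h \, \Im u) \exp\Big(\frac{i\mu_0 \Re u}{\pi}\Big).
\]
Then $\|W\|^2$ and the measure of the support of $W$ are both $\asymp \beta^2\eta/(hH)$.

\subsection{Spectral localization}

\begin{lem}\label{lem: localize}
Let $\Gamma$ be cofinite, and let $\Phi$ and $M$ be as in Lemma {\rm\ref{lem: Poincare}}. Suppose that $\ba \neq 0$ and
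\begin{equation}\label{eq: saturation}
M \ll M_0, \qquad \|\RP\Phi\|^2 \gg M_0\|\ba\|^2\|W\|^2 .
\end{equation}
Then $\Delta(\SF;N) \gg M_0 hH$ for the family
\begin{equation}\label{eq: F}
\SF = \big\{ \pi : |\mu_{\pi}-\mu_0| \le C_1H, \ |\Im \mu_{\pi}| \le C_1h \big\},
\end{equation}
where $C_1$ depends only on the implied constants in {\rm\eqref{eq: saturation}}.
\end{lem}

\begin{proof}
The function $\RP\Phi$ is a sum of multiples of left translates of $\psi(x)W(y,u)$. By \eqref{eq: Casimir}, applying the two Casimir operators to $\RP\Phi$ amounts to applying to $W$ the operators
\[
\nabla = -y^2\partial_y^2 - 2\pi i y \partial_u, \qquad \nabla' = -\bar y^2\partial_{\bar y}^2 - 2\pi i \bar y \partial_{\bar u} .
\]
When $-2\pi i y\partial_u$ falls on the exponential, it produces the factor $\mu_0 y$. Thus, by \eqref{eq: parameters}, we have pointwise
\[
(\nabla-\mu_0)W \ll (\beta\eta)^{-2} + H + \beta|\mu_0| \ll H .
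\]
Next,
\begin{align*}
\nabla' - \nabla = (y^2-\bar y^2)\partial_y^2 & + \bar y^2(\partial_y+\partial_{\bar y})(\partial_y-\partial_{\bar y}) \\
& + 2\pi i (y-\bar y)\partial_u + 2\pi i \bar y(\partial_u-\partial_{\bar u}),
\end{align*}
and hence
\[
(\nabla'-\nabla)W \ll \beta^{-2}\eta^{-1} + \beta\eta(H+|\mu_0|) + h \ll h .
\]
Apply \eqref{eq: Bessel ineq} and \eqref{eq: P bound} to the Poincar\'e series of these two functions. After moving the Casimir operators onto $\iota_{\pi}v$, we obtain
\[
\int_{\Pi} \bigg( \frac{|\mu_{\pi}-\mu_0|^2}{H^2} + \frac{|\Im \mu_{\pi}|^2}{h^2} \bigg) \|\RP\Phi\|_{\pi}^2 \, d\pi \ll M\|\ba\|^2\|W\|^2 \ll \|\RP\Phi\|^2 .
\]
Since $\RP\Phi$ has mean zero, \eqref{eq: Bessel ineq} is an equality for it. So, for $C_1$ large, at least half of $\|\RP\Phi\|^2$ comes from $\SF$. By \eqref{eq: unfold} and \eqref{eq: I bound},
\[
M_0\|\ba\|^2\|W\|^2 \ll \int_{\SF} \|\RP\Phi\|_{\pi}^2 \, d\pi \ll \vol(U)\|W\|^2 \Delta(\SF;N)\|\ba\|^2 .
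\]
The lemma follows, as $\vol(U) = 4/(hH)$.
\end{proof}

Now let $\Gamma$ be the image of $\Gamma_0(q)$. If $\ba$ is supported at the single point $m=1/2$, and $N = 1/4$, then $M=1$, because $U$ has diameter less than $1 \le |q|$. Lemmas \ref{lem: Poincare} and \ref{lem: localize} yield
\begin{equation}\label{eq: mass}
\Delta(\SF;1/4) \gg hH .
\end{equation}

\subsection{Coherence along a closed horocycle}

\begin{lem}\label{lem: coherence}
There are absolute constants $\delta, C_1 > 0$ with the following property. Let $Z \ge h$, and suppose that $\mu_0=0$ or $Z \le \delta H$. Then, for $\SF$ as in {\rm\eqref{eq: F}},
\[
\Delta \big(\SF; 2|q|^2Z^2 \big) \gg (h+Z)(H+Z).
\]
\end{lem}

\begin{proof}
By \eqref{eq: rho}, replacing $\Gamma$ by $\ra(t)\Gamma\ra(t)^{-1}$ only relabels the index $m$ of $\rho_{\pi}(m)$ as $m/t$. We make this replacement with $t = iqZ$, so that we are to work with $N=2$. Now the elements of $\Gamma$ have determinant $1$ and bottom row $(c,d) \in Z^{-1}\BZ[i] \times \BZ[i]$, and $\Gamma$ contains $\bn(c)$ for every $c \in Z^{-1}\BZ[i]$. Further, $\Lambda = qZ \cdot \BZ[i]$, the multipliers are $\pm1$, and $Q = Z^{-2}$. Thus
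\[
M \ll M_0 = (1+Z/h)(1+Z/H).
\]
Let $\ba$ be the indicator function of $\Lambda' \cap (1+B(\beta/10))$. The square lattice dual to $\Lambda$ has mesh at most $1/h \le \beta^3\eta$, so
\begin{equation}\label{eq: count}
\sum_m a_m = \|\ba\|^2 \asymp \beta^2\eta V .
\end{equation}
We shall bound $\RP\Phi$ from below on the set $\mathscr{T} \subset \mathscr{S}$ of $g = [x,y,u]$ with
\[
x \in iB(\delta/(\beta\eta)), \qquad y \in 1+B(\delta\beta), \qquad u \in \tfrac14 U .
\]
It has measure $\asymp \delta^4/(hH)$. It injects into $\Gamma_{\infty}\backslash G$, since $y$ is near $1$ and $1/(\beta\eta) \le \beta^2 Z$.

\smallskip
{\it Step 1: The terms that occur.} Let $g \in \mathscr{T}$, and suppose that $\Phi(\gamma g) \neq 0$, where $\gamma$ has bottom row $(c,d)$. Then $j = cx+d \neq 0$, and $\gamma g = [x',y',u']$ with
\[
y' = y/j^2, \qquad u' = u+cy/j .
\]
The support of $W$ forces $j^2 = 1+O(\beta)$ and $c/j \in iB(O(1/h))$. By \eqref{eq: parameters}, it follows that
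\[
\theta = cx/j \in B\big(O(\delta\beta^2)\big).
\]
So the Gaussian integer $d = j(1-\theta)$ satisfies $d^2 = 1+O(\beta)$, and hence $d = \pm1$. Modulo $\rn(\Lambda)$, we may therefore assume that $\gamma = \bn(c)$. Then $1/j = 1-\theta$ and $x' = x/j = x-\theta x$.

\smallskip
{\it Step 2: Their phases.} For $m$ in the support of $\ba$, both $(m-1)x$ and $m\theta x$ lie in $iB(O(\delta/\eta))$, so their real parts are $O(\delta)$. Thus
\[
\psi(mx') = \psi(x)(1+O(\delta)).
\]
Suppose that $\mu_0 \neq 0$. We have $c = (c/j)j \in iB(O(1/h))$, so $\Re c \ll 1/H \le \delta/Z$. For $\delta$ small this forces $\Re c = 0$. Consequently,
\[
\mu_0 \Re(u'-u) = \mu_0\Re (cy(1-\theta)) \ll \frac{H}{\beta} \cdot \frac1h \cdot \delta\beta\eta = \delta .
\]
This is trivially true if $\mu_0=0$ as well. Hence every non-zero term $\psi(mx')W(my',u')$ in $\RP\Phi(g)$ is a positive multiple of
\[
\psi(x)\exp(i\mu_0 \Re u/\pi)(1+O(\delta)).
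\]

\smallskip
{\it Step 3: Their number.} Conversely, let $c \in Z^{-1}\BZ[i] \cap \delta U$ and $\gamma=\bn(c)$. Then $j \in 1+B(O(\delta\beta^2))$. For $\delta$ small, we get $u' \in \frac12 U$ and $my' \in 1+B(\beta/2)$, so $|W(my',u')| = 1$ for all $m$ in the support of $\ba$.

We now fix $\delta$ as a sufficiently small absolute constant. There are $\gg M_0$ such $c$, and so, by Step 2,
\[
|\RP\Phi(g)| \gg M_0\|\ba\|^2/\sqrt{V}, \qquad (g \in \mathscr{T}).
\]
By Lemma \ref{lem: Poincare}, each point of $\Gamma\backslash G$ has at most $M$ preimages in $\mathscr{T}$. In view of \eqref{eq: count},
\[
\|\RP\Phi\|^2 \ge \frac1M \int_{\mathscr{T}} |\RP\Phi|^2 \gg \frac{M_0\|\ba\|^4}{VhH} \asymp M_0\|\ba\|^2\|W\|^2 .
\]
This is \eqref{eq: saturation}, and Lemma \ref{lem: localize} completes the proof.
\end{proof}

\subsection{Conclusion}\label{sec: conclusion}

Let $C_1$ be large enough for both \eqref{eq: mass} and Lemma \ref{lem: coherence}, and fix a sufficiently small $\beta \le 1/(2C_1)$. Put $R = \max\{K,P\}$, $S = \min\{K,P\}$, and $Z = \sqrt{N/2}/|q|$. We need the lower bound $(R^2+Z)(RS+Z)$.

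First choose
\[
\mu_0 = \pm R^2/16, \qquad H = \beta R^2/16, \qquad h = \beta RS/16,
\]
with the upper sign if $K \ge P$ and the lower sign otherwise. Since $\eta h = \beta S^2/16$, the conditions \eqref{eq: parameters} hold for $C$ large. By \eqref{eq: mu}, every $\pi \in \SF$ belongs to the principal series and satisfies
\[
\kappa^2+p^2 \le R^2, \qquad \pm(\kappa^2-p^2) \ge R^2/9, \qquad |\kappa p| \le RS/16 .
\]
Hence $|\kappa| \le K$ and $|p| \le P$. The desired bound follows from \eqref{eq: mass} if $Z \le h$, and from Lemma \ref{lem: coherence} if $h \le Z \le \delta H$.

In the remaining case we have $Z \gg R^2$ and $Z \ge \beta^{-3}$, and the desired bound is $Z^2$. It follows from Lemma \ref{lem: coherence} with $\mu_0=0$ and $h=H=\beta^{-3}$, because the family $\SF$ is then bounded and lies in our rectangle for $C$ large.

\part*{II. Arithmetic Part}

\section{Main Results II: The Large Sieve over Number Fields}

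\subsection{Notation over number fields}

Let $F$ be a number field with different $\fd$, and let $A = F \otimes \BR$. For a non-zero integral ideal $\fq$, let $\Pi_c(\fq)$ be the set of cuspidal automorphic representations of $\PGL_2(\mathbb{A}_F)$ of conductor dividing $\fq$. For $\pi \in \Pi_c(\fq)$, let $\lambda_{\pi}(\fn)$ be the coefficients of $L(s,\pi)$. Let $\mu_{\pi}$ be the Casimir eigenvalue of $\pi_{\infty}$, and write $\mu_{\pi,w} = \frac14+t_{\pi,w}^2$ at each place $w | \infty$. Define the harmonic weight $\omega_{\pi}$ by
\[
\frac1{\omega_{\pi}} = \mathop{\mathrm{Res}}_{s=1} \sum_{\fn} \frac{|\lambda_{\pi}(\fn)|^2}{\RN\fn^{s}} .
\]
For conductor $(1)$, this weight is $1/L(1,\Sym\pi)$ times a constant depending only on $F$. For $\SF \subset \Pi_c(\fq)$, let $\Delta_c(\SF;N)$ be the least constant such that, for all $\ba$,
\[
\sum_{\pi \in \SF} \omega_{\pi} \bigg| \sum_{\RN\fn \le N} a_{\fn}\lambda_{\pi}(\fn) \bigg|^2 \le \Delta_c(\SF;N)\|\ba\|^2 .
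\]
From now on, implied constants may depend on $F$.

\subsection{First application: The inequalities of Deshouillers--Iwaniec and Jutila}

Put $\vartheta(\fq) = \prod_{\fp | \fq}(1+1/\RN\fp)$.

\begin{thm}\label{thm: field}
If $\SF \subset \Pi_c(\fq)$ is $(h,H)$-admissible, then
\[
\Delta_c(\SF;N) \ll \vartheta(\fq) \sqrt{(\RN\fq \, \RN h+N)(\RN\fq \, \RN H+N)} .
\]
\end{thm}

\begin{cor}\label{cor: field}
For each $w|\infty$, let $T_w \in \BC$ and $K_w \ge 1$. Let $\SF$ consist of those $\pi \in \Pi_c(\fq)$ with $|t_{\pi,w}-T_w| \le K_w$ for all $w$. Then
\[
\Delta_c(\SF;N) \ll \vartheta(\fq) \bigg( \RN\fq \prod_{w|\infty} \big(K_w(|T_w|+K_w)\big)^{[F_w:\BR]} + N \bigg).
\]
\end{cor}

This has the shape `size plus length' in the level and in all the spectral parameters at once. It covers Maass forms as well as holomorphic Hilbert modular forms, including those of a single weight.

\subsection{Second application: Thin families over quadratic fields}

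\begin{thm}\label{thm: quadratic}
Let $F$ be a quadratic field.

{\rm(1)} Suppose that $F$ is imaginary. Let $K,P \ge 1/2$, with $K+P$ sufficiently large in terms of $F$. Let $\SF$ consist of those $\pi \in \Pi_c(1)$ with $|\kappa| \le K$ and $|p| \le P$. Then, for $N \ge 1$,
\[
\big(K^2+P^2\big)\sqrt{N}+N \ll \Delta_c(\SF;N) \ll \big(K^2+P^2\big)\big(KP+\sqrt{N}\big)+N .
\]

{\rm(2)} Suppose that $F$ is real. Let $K$ be sufficiently large in terms of $F$. Let $\SF$ consist of the holomorphic $\pi \in \Pi_c(1)$ of parallel weight $(k,k)$ with $k \le K$. Then, for $N \ge 1$,
\[
K^2\sqrt{N}+N \ll \Delta_c(\SF;N) \ll K^3+K^2\sqrt{N}+N .
\]
\end{thm}

On choosing $P=1/2$, we obtain the following.

\begin{cor}
For the spherical Hecke--Maass cusp forms of level one with $|\kappa| \le K$ over an imaginary quadratic field, we have
\[
\Delta_c(\SF;N) \asymp K^2\sqrt{N}+N
\]
for $K$ large and $N \ge K^2$. In particular, {\rm\eqref{eq: conj}} fails for $N=K^{\alpha}$ whenever $2<\alpha<4$.
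\end{cor}

The dyadic restriction in \eqref{eq: conj} is immaterial, as the sequence constructed in \S \ref{sec: bias} obeys it. For $N \le K^2$ we have the expected bound $O(K^3)$.

\section{Proof of Theorem \ref{thm: field}: The Passage to Hecke Eigenvalues}

Let $\mathrm{K}_0(\fq)$ be the usual compact open subgroup of $\PGL_2$ over the finite adeles. We give $\mathrm{K}_0(1)$ volume $1$, so that $\mathrm{K}_0(\fq)$ has volume $1/(\vartheta(\fq)\RN\fq)$.

For $\pi \in \Pi_c(\fq)$ and $v \in \pi_{\infty}^{\infty}$, let $\varphi_v \in \pi$ have archimedean component $v$ and be the newvector at the finite places. We normalize it so that, for a finite idele $t$ with ideal $\ft$,
\begin{equation}\label{eq: adelic}
\varphi_v(\rn(x)\ra(y)\ra(t)) = \sum_{m \in (\ft\fd)^{-1} \smallsetminus \{0\}} \frac{\lambda_{\pi}(m\ft\fd)}{\sqrt{\RN(m\ft\fd)}} \, v(my)\psi(mx), \qquad (x \in A, \ y \in A^{\times}).
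\end{equation}
By the Rankin--Selberg formula for the Petersson norm (see \cite[\S 2.2]{MV}), we have $\|\varphi_v\|^2 = c_F\|v\|^2/\omega_{\pi}$, where $c_F>0$ depends only on $F$.

At the cost of a factor equal to the class number, we may assume that $\ba$ is supported on the class of $\ft\fd$, for a fixed $t$. Define
\[
\Gamma = \PGL_2(F) \cap \ra(t)\mathrm{K}_0(\fq)\ra(t)^{-1},
\]
regarded as a discrete subgroup of $G$. Then $\Lambda = \ft$, and the multipliers are units. For $\gamma \in \Gamma$ we have $c^2/\det\gamma \in (\fq\ft^{-1})^2$, so \eqref{eq: Q} holds with $Q = \RN\fq/\RN\ft$.

The map $g \mapsto g\,\ra(t)$ identifies $\Gamma\backslash G$ with an open subset of $\PGL_2(F)\backslash\PGL_2(\mathbb{A}_F)/\mathrm{K}_0(\fq)$. On extending functions by zero, we see from the orthogonality of cuspidal representations that $\Pi_c(\fq)$ is a spectrum for $\Gamma$, with the counting measure and the maps
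\[
\iota_{\pi}v(g) = \bigg(\frac{\omega_{\pi}}{c_F\vartheta(\fq)\RN\fq}\bigg)^{1/2} \varphi_v(g\,\ra(t)).
\]
By \eqref{eq: rho} and \eqref{eq: adelic},
\[
\rho_{\pi}(m) = c'_F \bigg(\frac{\omega_{\pi}}{\vartheta(\fq)\RN\fq}\bigg)^{1/2} \lambda_{\pi}(m\ft\fd)
\]
for a constant $c'_F>0$. For each $\fn$ in the support of $\ba$, choose one $m$ with $\fn = m\ft\fd$. These $m$ form a reduced set, and $\RN m/Q \le N/\RN\fq$. Theorem \ref{thm: field} now follows from Theorem \ref{thm: general}.

For Corollary \ref{cor: field}, take the $F_w$ as blocks and put $R_w = |T_w|+K_w$. Then $|\mu_{\pi,w}| \le 2R_w^2$ and $|\mu_{\pi,w}-\mu_{\pi',w}| \le 4K_wR_w$. So the family is admissible with $h_w=H_w=8K_wR_w$.

\section{Proof of Theorem \ref{thm: quadratic}: The Bias of Base Change}

The upper bounds are cases of Theorem \ref{thm: field}. In (1), we enlarge $K$ and $P$ to be at least $1$, and take $h=2KP$ and $H=K^2+P^2$. In (2), we regard $\BR^2$ as one block, and take $h=K$ and $H=K^2$. It remains to prove the lower bounds.

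\subsection{Preparations}

Let $\chi$ be the quadratic character of $F$, so that $\chi^2$ is the principal character modulo the discriminant. Let $g$ be a Hecke cusp form for $\SL_2(\BZ)$, either Maass with parameter $t_g$ or holomorphic of weight $k$. Let $\pi_g$ be its base change to $F$.

By \cite{Langlands}, $\pi_g$ is cuspidal unless $g \cong g\otimes\chi$, and it determines $g$ up to twist by $\chi$. As $g \otimes \chi$ is ramified, $g \mapsto \pi_g$ is an injection into $\Pi_c(1)$. For $F$ imaginary, the parameter $(\kappa,p)$ of $\pi_g$ is $(2t_g,0)$ or $(0,k-1)$. For $F$ real and $g$ holomorphic, $\pi_g$ has weight $(k,k)$.

In particular, $\SF$ contains a fixed $\pi_g$, namely the base change of the first Maass form or of the form of weight $12$. Taking $a_{\fn} = \overline{\lambda_{\pi_g}(\fn)}$, we get $\Delta_c(\SF;N) \gg N$ by Rankin--Selberg theory for this one form.

A comparison of Euler factors at the split, inert, and ramified primes shows that, for a positive rational integer $n$,
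\begin{equation}\label{eq: Asai}
\lambda_{\pi_g}((n)) = \sum_{de=n} \lambda_g(d^2)\chi(e).
\end{equation}
Moreover, $L(s,\Sym\pi_g) = L(s,\Sym g)L(s,\Sym g\otimes\chi)$. Hence
\begin{equation}\label{eq: weights}
\omega_{\pi_g} \asymp \frac{\alpha_g}{L_g}, \qquad \text{where } \ \alpha_g = \frac1{L(1,\Sym g)}, \quad L_g = \frac{L(1,\Sym g\otimes\chi)}{L(2,\chi^2)} > 0 .
\end{equation}

\subsection{Application of Kuznetsov and Petersson}

In case (1) with $K \ge P$, let $R=K/2$, and let $\SG$ be the set of Maass forms $g$ with $t_g \le R$. Otherwise, let $R=P$ in case (1) and $R=K$ in case (2), and let $\SG$ be the set of holomorphic $g$ with $R/2<k \le R$. Then $\pi_g \in \SF$ for all $g \in \SG$. We need to prove that $\Delta_c(\SF;N) \gg R^2\sqrt{N}$.

\begin{lem}\label{lem: orth}
Put $\Omega = \sum_{g \in \SG}\alpha_g$. Then $\Omega \asymp R^2$, and for $1 < d \le R^{3/2}$ we have
\[
\sum_{g \in \SG} \alpha_g\lambda_g(d^2) \ll \Omega R^{-1/13}.
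\]
\end{lem}

\begin{proof}
For Maass forms, Kuznetsov \cite[Theorem 6]{Kuznetsov} proved that
\[
\sum_{t_g \le R} \alpha_g\lambda_g(n)^2 = cR^2 + O_{\varepsilon}\big(R\log R+Rn^{\varepsilon}+n^{1/2+\varepsilon}\big)
\]
for an absolute constant $c>0$. The claim follows by M\"obius inversion of $\lambda_g(n)^2 = \sum_{d|n}\lambda_g(d^2)$.

For holomorphic forms, the Petersson formula with the Weil bound gives (see \cite[Corollary 2.2]{ILS})
\[
\sum_{g \text{ of weight } k} \alpha_g\lambda_g(d^2) = \frac{k-1}{2\pi^2}\big(\delta_{d,1}+O_{\varepsilon}\big(d^{1/2+\varepsilon}k^{-5/6}\big)\big),
\]
and it suffices to sum over the even $k$ in $(R/2, R]$.
\end{proof}

\subsection{The biased sum}\label{sec: bias}

Fix a non-zero $\phi \in C_c^{\infty}(3/4,1)$ with $\phi \ge 0$. For $X = \sqrt{N} \ge 1$, let $a_{(n)} = \chi(n)\phi(n/X)$ for positive rational integers $n$, and let $a_{\fn}=0$ for all other ideals. Thus $\|\ba\|^2 \ll X$. By \eqref{eq: Asai},
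\[
S_g(X) = \sum_{\fn} a_{\fn}\lambda_{\pi_g}(\fn) = \sum_{d, e} \chi(d)\lambda_g(d^2)\chi^2(e)\phi(de/X).
\]
We have $\sum_e \chi^2(e)\phi(e/X) = c_0X+O(1)$ for a constant $c_0>0$. So, for $X \le R^{3/2}$, Lemma \ref{lem: orth} yields
\begin{equation}\label{eq: first moment}
\sum_{g \in \SG} \alpha_gS_g(X) = c_0X\Omega \big(1+O\big(X^{-1}+R^{-1/14}\big)\big).
\end{equation}

For larger $X$, let $\widetilde{\phi}$ be the Mellin transform of $\phi$, and write
\[
S_g(X) = \frac1{2\pi i}\int_{(2)} \frac{L(s,\chi^2)L(s,\Sym g\otimes\chi)}{L(2s,\chi^2)} \widetilde{\phi}(s)X^s ds .
\]
The function $L(s,\Sym g\otimes\chi)$ is entire by \cite{GJ}. For $\Re s \ge 1/2$ it satisfies the convexity bound $O_{\varepsilon}((R^2|s|^3)^{1/4+\varepsilon})$ (see \cite{Li} for the required estimate at the edge of the critical strip). Shifting the contour to $\Re s = 3/5$, we obtain
\begin{equation}\label{eq: individual}
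S_g(X) = c_0XL_g + O\big(XR^{-1/11}\big), \qquad (X \ge R^{3/2}).
\end{equation}
On comparing \eqref{eq: first moment} and \eqref{eq: individual} at $X=R^{3/2}$, we infer that
\begin{equation}\label{eq: L moment}
\sum_{g \in \SG} \alpha_gL_g = \Omega\big(1+O\big(R^{-1/14}\big)\big).
\end{equation}
In turn, \eqref{eq: individual} and \eqref{eq: L moment} show that \eqref{eq: first moment} holds for all $X \ge 1$.

\subsection{Conclusion}

Let $X$ exceed a large constant. By Cauchy--Schwarz, along with \eqref{eq: weights}, \eqref{eq: first moment}, and \eqref{eq: L moment},
\[
\Delta_c(\SF;N)\|\ba\|^2 \gg \sum_{g \in \SG} \frac{\alpha_g}{L_g}|S_g(X)|^2 \ge \frac{\big|\sum_g\alpha_gS_g(X)\big|^2}{\sum_g\alpha_gL_g} \gg \Omega X^2 .
\]
Hence $\Delta_c(\SF;N) \gg R^2X$. For bounded $X$, we use instead the sequence supported on $\fn=(1)$, and the same inequality gives $\Delta_c(\SF;N) \gg \Omega^2/\sum_g\alpha_gL_g \gg R^2$. This proves Theorem \ref{thm: quadratic}.

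\end{document}
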